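\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newtheorem{rmk}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathbf I}
\newcommand{\var}{\mathrm{var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Eigen selection beyond Gaussians:\\ clustering log-concave mixtures in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that clusters a separated mixture of any fixed number of log-concave distributions. The shapes and covariance matrices of the clusters are unknown, may differ, and may be arbitrarily ill-conditioned. If the mixing proportions are at least a constant $w$, it suffices that every pair of clusters has Fisher separation $\Delta\ge C\log(1/w)$, and the misclustering rate is then $e^{-c\Delta}+o(1)$. Both bounds are optimal up to the absolute constants. The method also separates clusters that differ only in covariance, tolerates adversarial outliers, and solves list-decodable covariance estimation for every log-concave law. It works by selecting eigenvectors of non-linear affinity matrices and of randomly contracted cumulant tensors. Its main component is a polynomial-time form of projection pursuit with a global guarantee.

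{\small\bf KEY WORDS}: clustering, eigen selection, log-concave distributions, non-linear kernels, affine invariance, projection pursuit, robustness.
\end{abstract}

\section{Introduction}

Clustering asks for the groups in a data set when no labels are given. Spectral methods answer with a few eigenvectors of an affinity matrix, and their success depends on which eigenvectors are used. \citet{HTF} studied this choice for two Gaussian clusters with a common, well-conditioned covariance matrix. They showed that a leading eigenvector of the linear affinity matrix can be useless, and they gave a rule for discarding it. They left three directions open: more clusters, non-Gaussian clusters, and eigen selection for non-linear kernels.

These directions lead to one question. Suppose that any two clusters could be told apart by Fisher's linear discriminant if the labels were known. Can the clusters be found efficiently without the labels and without a parametric model? The standard nonparametric notion of a single cluster is a log-concave distribution. This class contains the Gaussian and Laplace laws and the uniform law on every convex body. The question is difficult because a separating direction may have very small variance. Large eigenvalues then say nothing about the labels, and whitening makes all non-zero eigenvalues of the linear affinity matrix equal. Higher moments reveal such directions in Gaussian mixtures, but a single log-concave cluster already has unknown non-Gaussian moments of its own.

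In this paper, we answer the question affirmatively for any fixed number of clusters with proportions bounded below. Theorem \ref{t1} needs only Fisher separation of the optimal order, with no dependence on the dimension. Theorem \ref{t2} allows clusters that are separated by their covariance matrices, together with adversarial corruption. Theorem \ref{t3} estimates the mean and covariance of a log-concave cluster, up to a short list, even when most of the data are arbitrary.

The algorithm uses eigen selection twice. First, we form polynomial affinity matrices adapted to the data, and we use an eigenvector only when its eigenvalue is larger than one cluster can explain. When no such eigenvalue remains, the cumulant tensors of the data have bounded flattenings. We then show that, up to independent Gaussian noise, \emph{every} low-dimensional projection of such data is reached with inverse polynomial probability by a short random walk along selected eigenvectors (Proposition \ref{p1}). This is the main new idea. It gives a global guarantee for projection pursuit \citep{FT,Huber}, and it may be useful elsewhere.

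Earlier work falls into two groups. The first allows non-Gaussian clusters but measures separation against the \emph{largest} standard deviation of a cluster. It includes spectral methods for log-concave mixtures \citep{AM,KSV}, sum-of-squares methods \citep{HL,KSS}, and the implicit moment method of \citet{LL}. These guarantees can be destroyed by changing the units of one feature. The second group is affine invariant but restricts the distributions. Gaussian mixtures are treated by \citet{BV}, \citet{MV} and \citet{DDW}. \citet{CV} find a margin in an affine image of a symmetric log-concave product law. Robust clustering \citep{BK,DHKK} and list-decodable covariance estimation \citep{IK} rest on sum-of-squares certificates of anti-concentration, which were available essentially for affine images of rotation invariant laws. \citet{BKRTV} extended the certificates to a class containing certain product laws and $\ell_q$ balls, at quasi-polynomial cost. To our knowledge, no polynomial-time algorithm was known for general log-concave laws in any of our three problems. We do not use sum-of-squares certificates.

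Several tools are borrowed. Splitting and trimming along a polynomial is the multifilter of \citet{DKS18} and \citet{DKLPP}. Appell polynomials appear in clustering as the adjusted polynomials of \citet{LL}. Gaussian contractions that succeed with inverse polynomial probability come from tensor decomposition \citep{MSS}, and our progress argument follows the weak regularity lemma \citep{FK}. Lemma \ref{l1}, a dimension-free moment bound, is not claimed as new; its origin is described in Section \ref{stech}.

The rest of the paper is organized as follows. Section \ref{s2} gives the model and notations. Section \ref{s3} develops the algorithm, and Section \ref{s4} states its guarantees. A short discussion follows. All proofs are in the Supplementary Material.

\section{Model setting and notations}\label{s2}

We observe $x_1,\ldots,x_n\in\R^p$. The pairs $(x_i,Y_i)$ are i.i.d., the labels $Y_i$ are latent, and
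\begin{equation}\label{model}
\mathbb P(Y_i=k)=\pi_k\ge w,\qquad x_i\mid Y_i=k\ \sim\ \nu_k,\qquad k=1,\ldots,K.
\end{equation}
Each $\nu_k$ has a log-concave density, with mean $\mu_k$ and covariance $\Sigma_k$. Only $K\ge2$ and $w$ are known. Note that $K\le 1/w$.

We write $|\cdot|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix or tensor, and $\|\cdot\|$ for the spectral norm. The Fisher separation is
\[
\Delta_{jk}^2=(\mu_j-\mu_k)^\top(\Sigma_j+\Sigma_k)^{-1}(\mu_j-\mu_k),\qquad \Delta=\min_{j\ne k}\Delta_{jk}.
\]
A discrepancy that also registers differences in covariance is
\[
D\big((\mu_j,\Sigma_j),(\mu_k,\Sigma_k)\big)=\Delta_{jk}+|\Sigma_j^{-1/2}\Sigma_k\Sigma_j^{-1/2}-\Id|+|\Sigma_k^{-1/2}\Sigma_j\Sigma_k^{-1/2}-\Id|.
\]
Both are affine invariant. Put $\sigma_k(v)=(v^\top\Sigma_kv)^{1/2}$ and
\[
q(s)=\max_k\sup_{v\neq0}\nu_k\{x:|\ip v{x-\mu_k}|\ge s\,\sigma_k(v)\}.
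\]
We always have $q(s)\le e^{1-s}$, and $q(s)\le e^{-s^2/2}$ for Gaussian clusters.

A law is \emph{isotropic} if it has mean $0$ and covariance $\Id$. A \emph{slab of half-width $h$} is a set $\{x:|\ip ux-a|\le h\}$ with $|u|=1$. For $S\subset[n]$, let $P_S$ be the empirical law of $(x_i)_{i\in S}$, with expectation $\E_S$, mean $\mu_S$ and covariance $\Sigma_S$. The \emph{$S$-coordinates} of $x$ are $\Sigma_S^{-1/2}(x-\mu_S)$.

For a law $P$, let $\Lambda(z)=\log\E_Pe^{\ip zx}$. Its cumulant tensors and Appell tensors are
\[
\kappa_m=\nabla^m\Lambda(0),\qquad A^P_m(x)=\nabla_z^m\,e^{\ip zx-\Lambda(z)}\big|_{z=0}.
\]
They are symmetric and are computed from the moments of order at most $m$. If $P$ is isotropic, then $A_1^P=x$ and $A_2^P=xx^\top-\Id$. Differentiating $\E_Pe^{\ip zx-\Lambda(z)}=1$ and $\E_P[xe^{\ip zx-\Lambda(z)}]=\nabla\Lambda(z)$ gives
\begin{equation}\label{appell}
\E_PA_m^P=0,\qquad \E_P[x\otimes A_m^P]=\kappa_{m+1},\qquad m\ge1.
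\end{equation}
We write $A^S_m$ for the Appell tensors of $P_S$ in $S$-coordinates.

Constants $c,C$ without arguments are absolute. Running time counts real arithmetic operations. Elementary functions, eigendecompositions and Gaussian sampling are treated as exact.

\section{Algorithm}\label{s3}

\subsection{Motivation if a single cluster were observed}

To select eigenvectors, we need to know how large an eigenvalue a single cluster can produce. For the kernel $\ip{A_m(x)}{A_m(x')}$, the answer does not depend on the dimension.

\begin{lem}\label{l1}
There are constants $\Gamma_m\ge1$, depending only on $m$, such that every isotropic log-concave law $\nu$ and every tensor $T$ of order $m\ge 1$ satisfy
$(\E_\nu\ip T{A^\nu_m}^4)^{1/4}\le\Gamma_m|T|$.
\end{lem}

For a subset $S$ of the data, consider the affinity matrix
\[
\mathbf K_m=\Big(|S|^{-1}\ip{A^S_m(x_i)}{A^S_m(x_j)}\Big)_{i,j\in S}.
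\]
Its top eigenvalue is $\max_{|T|=1}\E_S\ip T{A_m^S}^2$. The corresponding eigenvector is proportional to the values of the maximizing polynomial at the data points. If the eigenvalue is very large, Lemma \ref{l1} suggests that this polynomial varies much less within each cluster than over $S$. It can then be used to split or trim $S$. The process stops at the following laws.

\begin{definition}
Let $B=(B_1,B_2,\ldots)$. A finitely supported isotropic law $P$ is \emph{$(t,B)$-regular} if $\E_P\ip T{A_m^P}^2\le B_m^2|T|^2$ for all $1\le m\le t$ and all $T$.
\end{definition}

\subsection{Eigen selection for projection pursuit}

A regular set can still contain several clusters. For example, one cluster may be very thin in a direction in which another is wide. We therefore need to search the low-dimensional projections of a regular law. The next procedure does so. It takes a target dimension $r$ and an accuracy $\zeta$. The integers $t_0,J$, the finite set $\mathcal N\subset\R^r\times\R^r$ and the numbers $\lambda,\tau,L$ are specified in Section \ref{sp1}. Only $L$ depends on $p$, and it has order $\sqrt{\log 2p}$.

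\begin{algo}[Eigen-selected pursuit]\label{a1}
Set $U=0\in\R^{r\times p}$. Draw a number uniformly from $\{0,\ldots,J\}$, repeat the following steps that many times, and return $U$.
\begin{enumerate}
\item Draw $(a,b)$ uniformly from $\mathcal N$.
\item Draw $\widehat N$ uniformly from the following matrices:
\begin{itemize}
\item $L^{-1}\kappa_j(G,\cdot,\cdot)$ for $3\le j\le t_0$, where $G$ is a fresh tensor of order $j-2$ with i.i.d.\ $N(0,1)$ entries;
\item $\E_P[\cos\ip a{Ux}A_m^P]$ and $\E_P[\sin\ip a{Ux}A_m^P]$ for $1\le m\le t_0$, reshaped to size $p\times p^{m-1}$.
\end{itemize}
\item Select the left singular vectors of $\widehat N$ whose singular values exceed $2\lambda$. If there are any, let $u$ be a uniformly chosen one with a random sign, and replace $U$ by $U+\tau bu^\top$.
\end{enumerate}
\end{algo}

Below, \emph{repeating} Algorithm \ref{a1} means running it $n(2p)^{C_1}$ times independently, where $C_1$ is the constant of Proposition \ref{p1}.

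\subsection{Eigen selection algorithm}

Fix $\beta\in(0,1/4]$. Put $M=64/\beta^3$, $\ell=2/\beta$ and $e_0=1$. For $m\ge1$, define recursively
\begin{equation}\label{const}
W_m=\sum_{l=1}^m\binom ml\Gamma_lM^{l/2}e_{m-l},\qquad B_m=7\ell W_m,\qquad e_m=\frac{B_m+W_m}{\sqrt\beta}.
\end{equation}
Let $h=\beta^3/(800B_2)$. The numbers $B_2,e_1,e_2$ and $1/h$ are at most $\beta^{-C}$. Finally, fix a degree $t\ge t_0(1,\beta h/4)$. None of the earlier constants depends on $t$.

\begin{algo}[Eigen-selected splitting]\label{a2}
Grow a tree of subsets with root $[n]$. Process each node $S$ as follows.
\begin{enumerate}
\item Discard $S$ if $|S|<3\beta n$ or $\Sigma_S$ is singular. Otherwise pass to $S$-coordinates.
\item If $\|\mathbf K_m\|\le B_m^2$ for all $m\le t$, go to Step 3. Otherwise take the smallest violating $m$ and a maximizing unit tensor $T$, and put $f=\ip T{A_m^S}/W_m$. Let $a$ and $b$ be the $\lceil\beta n\rceil$-th smallest and largest values of $f$ on $S$.
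\begin{enumerate}
\item If $b-a\ge2\ell$, create two children, by deleting either $\{f\le a\}$ or $\{f\ge b\}$.
\item Otherwise find $s\ge6\ell$ such that at least $32n/(\beta s^4)$ points of $S$ have $|f-a|\ge s$. Create one child by deleting these points.
\end{enumerate}
This finishes the node.
\item Repeat Algorithm \ref{a1} with $r=1$ and $\zeta=\beta h/4$. For each non-zero output, normalized to a unit vector $u$, look for a slab $\{|\ip ux-a|\le4h\}$ containing at least $\beta n/2$ points of $S$.
\item If such a slab is found, create two children, by deleting either the slab or $\{|\ip ux-a|>1/2\}$. Otherwise add $S$ to the output family $\mathcal S$.
\end{enumerate}
\end{algo}

The family $\mathcal S$ suffices for Theorems \ref{t2} and \ref{t3}. To reach the optimal separation, we use pursuit once more.

\begin{algo}[Clustering]\label{a3}
Let $\beta=w/8$ and $\zeta=w^{C_2}$, where $C_2$ is a large absolute constant.
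\begin{enumerate}
\item Run Algorithm \ref{a2} with $t=\max\{t_0(1,\beta h/4),\,t_0(K-1,\zeta)\}$.
\item For each $S\in\mathcal S$, repeat Algorithm \ref{a1} in $S$-coordinates with $r=K-1$ and accuracy $\zeta$. For each output $U$, form all sets $Z=\{i\in S:Ux_i\le b\text{ coordinatewise}\}$, $b\in\R^{K-1}$. There are at most $(n+1)^{K-1}$ of them. List every pair $(\mu_Z,\Sigma_Z)$ with $\Sigma_Z$ nonsingular, in the original coordinates.
\item For each $K$-tuple $(\widehat\mu_k,\widehat\Sigma_k)_{k\le K}$ from the list, put $\widehat v_{jk}=(\widehat\Sigma_j+\widehat\Sigma_k)^{-1}(\widehat\mu_j-\widehat\mu_k)$ and $\widehat\Delta_{jk}^2=\ip{\widehat v_{jk}}{\widehat\mu_j-\widehat\mu_k}$. Form the disjoint cells
\[
\mathcal C_k=\{x:|\ip{\widehat v_{jk}}{x-\widehat\mu_k}|<\widehat\Delta_{jk}^2/4\text{ for all }j\ne k\}.
\]
\item Among the tuples whose cells each contain at least $wn/2$ observations, choose one whose cells cover the most observations. Label $\mathcal C_k$ by $k$, and label uncovered points arbitrarily.
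\end{enumerate}
\end{algo}

\section{Theory}\label{s4}

We first state the guarantees for the two selection steps. A function $\varphi$ on $\R^r\times\R^r$ is called $1$-Lipschitz if it is so in each of its two arguments.

\begin{prop}\label{p1}
For every $r\ge1$ and $\zeta\in(0,1)$ there is an integer $t_0=t_0(r,\zeta)\ge2$, and for every $B$ there is an integer $C_1=C_1(r,\zeta,B)$, with the following property. Let $P$ be $(t_0,B)$-regular on $\R^p$, and let $V\in\R^{r\times p}$ be any matrix with $|V|\le1$. With probability at least $(2p)^{-C_1}$, Algorithm \ref{a1} returns a matrix $U$ for which $R=V-U$ satisfies $|R|\le1$ and
\begin{equation}\label{good}
\big|\E\varphi(Ux,Rx)-\E\varphi(Ux,R\xi)\big|\le\zeta
\end{equation}
for all $1$-Lipschitz $\varphi$ with values in $[0,1]$. Here $x\sim P$ and $\xi\sim N(0,\Id)$ are independent.
\end{prop}

The algorithm does not know $V$. It cannot recover $V$ itself in general, since a Gaussian law has no distinguished directions. Proposition \ref{p1} says that Gaussian noise is the only obstruction.

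\begin{definition}
A set $I\subset[n]$ is \emph{faithful} to a log-concave law $\nu$ if $\E_Ig^2\le2\E_\nu g^2$ for every polynomial $g$ of degree at most $2t$, and $P_I(A)\le2\nu(A)+\beta^2/4$ for every slab $A$.
\end{definition}

\begin{prop}\label{p2}
Let $x_1,\ldots,x_n$ be arbitrary, with $n\ge1/\beta$. Algorithm \ref{a2} takes time $(np)^{C(\beta,t)}$ and returns at most $C(\beta)$ sets, each $(t,B)$-regular in its own coordinates. With probability at least $1-C(\beta)e^{-n}$, the following hold for every log-concave law $\nu$, with mean $\mu$ and covariance $\Sigma$, and every set $I$ faithful to it.
\begin{enumerate}
\item[(a)] If $|I|\ge4\beta n$, then $|I\setminus S|\le\beta n$ for some $S\in\mathcal S$.
\item[(b)] If $S\in\mathcal S$ and $|S\cap I|\ge2\beta n$, then in $S$-coordinates
\[
\Sigma\succeq\tfrac12\beta h^2\,\Id,\qquad|\mu|\le e_1,\qquad|\Sigma-\Id|\le e_2+e_1^2.
\]
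\end{enumerate}
\end{prop}

The main result follows. Misclustering rates are understood up to a permutation of the labels.

\begin{thm}\label{t1}
There are absolute constants $c,C>0$ and a constant $C(w)$ such that the following holds under model \eqref{model}. Suppose that $q(c\Delta)\le w^C$ and $n\ge(2p)^{C(w)}$. Then Algorithm \ref{a3} takes time $n^{C(w)}$. With probability at least $1-n^{-1/2}$, its misclustering rate, both on the sample and on a new observation, is at most
\[
2Kq(c\Delta)+n^{-1/3}.
\]
In particular, for an absolute constant $C'$, the condition $\Delta\ge C'\log(1/w)$ gives a rate of at most $e^{-c\Delta/2}+n^{-1/3}$ for all log-concave clusters.
\end{thm}

\begin{rmk}
Neither order can be improved, even when the distributions are known. The densities $\frac12e^{-|x|}$ and $\frac12e^{-|x-2\Delta|}$ have Fisher separation $\Delta$. With equal proportions, their Bayes error is $\frac12e^{-\Delta}$. With proportions $1-w$ and $w$ and with $\Delta<\frac12\log\{(1-w)/w\}$, the Bayes rule assigns no point at all to the second cluster.
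\end{rmk}

\begin{thm}\label{t2}
Let $\epsilon\in(0,1)$. Under model \eqref{model}, suppose that $D((\mu_j,\Sigma_j),(\mu_k,\Sigma_k))\ge(w\epsilon)^{-C}$ for all $j\ne k$, where $C$ is a large absolute constant. Let $n\ge(2p)^{C(w,\epsilon)}$. Suppose that an adversary inspects the sample and replaces at most $\eta n$ points, where $\eta\le w/10$. There is an algorithm that takes time $n^{C(w,\epsilon)}$ and, with probability at least $1-n^{-1/2}$, mislabels at most $(2\eta+\epsilon)n$ points.
\end{thm}

\begin{thm}\label{t3}
Let $\alpha\in(0,1/2]$ and $n\ge(2p)^{C(\alpha)}$. Suppose that the data contain an i.i.d.\ sample of size at least $\alpha n$ from a log-concave law with mean $\mu$ and covariance $\Sigma$. The other points are arbitrary and may depend on that sample. There is an algorithm that takes time $n^{C(\alpha)}$ and returns at most $4/\alpha$ pairs $(\widehat\mu,\widehat\Sigma)$. With probability at least $1-n^{-1/2}$, one of them satisfies
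\[
D\big((\widehat\mu,\widehat\Sigma),(\mu,\Sigma)\big)\le\alpha^{-C}.
\]
\end{thm}

Theorem \ref{t3} controls $\widehat\Sigma$ multiplicatively from both sides in every direction, whatever the condition number of $\Sigma$.

\section{Discussion}

We have shown that eigen selection with non-linear kernels clusters log-concave mixtures in polynomial time under affine invariant separation conditions. The result concerns computational possibility. The exponent $C(w)$ produced by the proof is very large, so we do not propose the algorithm for practice and report no experiments. Some growth of the exponent with $K$ is expected, in view of the statistical query lower bound of \citet{DKS17} for Gaussian clusters. Even for two Gaussian clusters with unknown covariance, \citet{DDW} give evidence that efficient methods need about $p^2$ observations. It would be interesting to know whether $C(w)$ can be polynomial in $1/w$, and what the optimal covariance separation in Theorem \ref{t2} is.

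\newpage
\renewcommand\thesection{S}
\renewcommand\theequation{S.\arabic{equation}}
\setcounter{equation}{0}
\section{Supplementary Material}

We use the following standard facts. In (F1)--(F3), $\nu$ is log-concave with mean $\mu$ and covariance $\Sigma$, and $\sigma(v)^2=v^\top\Sigma v$.
\begin{enumerate}
\item[(F1)] For $v\neq0$, $a\in\R$ and $s>0$, we have $\nu\{|\ip vx-a|\le s\sigma(v)\}\le2s$ and $\nu\{|\ip v{x-\mu}|\ge s\sigma(v)\}\le e^{1-s}$ \citep{LV}.
\item[(F2)] A polynomial $g$ of degree $m$ satisfies $\E_\nu g^4\le C(m)(\E_\nu g^2)^2$ \citep{CW}.
\item[(F3)] If $\mathcal C$ is convex and symmetric about a point, and $3\mathcal C$ is its dilation by $3$ about that point, then $1-\nu(3\mathcal C)\le(1-\nu(\mathcal C))^2$ \citep{LS,Guedon}.
\item[(F4)] For symmetric $p\times p$ matrices $N_i$ and i.i.d.\ standard normal $g_i$, we have $\E\|\sum g_iN_i\|\le(2\log2p)^{1/2}\|\sum N_i^2\|^{1/2}$ \citep{Tropp}.
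\end{enumerate}
We write $[s]_0^1=\min\{1,\max\{0,s\}\}$.

\subsection{Proof of Proposition \ref{p1}}\label{sp1}

We show that, whenever \eqref{good} fails, one step of the algorithm has an inverse polynomial chance of reducing $|V-U|^2$ by a constant. Suppose that the current $U$ has $|R|\le1$. Then $|U|\le2$, so $(Ux,Rx)$ and $(Ux,R\xi)$ have second moments at most $5$.

\emph{Step 1: reduction to finitely many frequencies.}
There are a finite set $\mathcal N\subset\R^{2r}$ and a number $\gamma>0$, depending only on $(r,\zeta)$, such that \eqref{good} holds whenever the characteristic functions of these two vectors differ by at most $\gamma$ on $\mathcal N$.

To see this, add independent $N(0,s^2\Id)$ noise to both vectors. This changes each expectation in \eqref{good} by at most $2s\sqrt r$, and we take $s=\zeta/(8\sqrt r)$. By Chebyshev's inequality, both smoothed laws have mass at most $\zeta/8$ outside a fixed ball. By Fourier inversion, their densities differ everywhere by at most the integral of the absolute difference of the characteristic functions against $e^{-s^2|\cdot|^2/2}$. Both characteristic functions are $\sqrt5$-Lipschitz. The integral is therefore as small as we wish if $\mathcal N$ is a fine grid in a large ball and $\gamma$ is small.

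Fix $\Omega\ge1$ such that $|b|\le\Omega$ for all $(a,b)\in\mathcal N$.

\emph{Step 2: reduction to finitely many tensors.}
For $(a,b)\in\mathcal N$, put $y=R^\top b$, $X=\ip yx$ and $\psi=e^{i\ip a{Ux}}$. Then $|y|\le\Omega$. Let $X'\sim N(0,|y|^2)$. The two characteristic functions at $(a,b)$ are $\E[\psi e^{iX}]$ and $\E\psi\,\E e^{iX'}$. Choose an even $t_0\ge2$ with
\[
\frac{\E X'^{\,t_0}}{t_0!}\le\frac{(\Omega^2/2)^{t_0/2}}{(t_0/2)!}\le\frac\gamma4 .
\]
Suppose that, for some $\varepsilon\le1$,
\begin{equation}\label{small}
|\ip{\kappa_j}{y^{\otimes j}}|\le\varepsilon\quad(3\le j\le t_0),\qquad
|\E[\psi\ip{A_m^P}{y^{\otimes m}}]|\le\varepsilon\quad(1\le m\le t_0).
\end{equation}
The first two cumulants of $X$ and $X'$ agree. The first condition therefore gives $\E X^m=\E X'^{\,m}+O(\varepsilon)$ for $m\le t_0$, with constants depending only on $t_0$ and $\Omega$. The definition of $A_l^P$ gives
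\[
X^m=\sum_{l=0}^m\binom ml\E[X^{m-l}]\,\ip{A^P_l}{y^{\otimes l}}.
\]
Hence the second condition gives $\E[\psi X^m]=\E\psi\,\E X'^{\,m}+O(\varepsilon)$. Expanding the exponentials to order $t_0-1$, we obtain
\[
|\E[\psi e^{iX}]-\E\psi\,\E e^{iX'}|\le O(\varepsilon)+\frac{\E X^{t_0}+\E X'^{\,t_0}}{t_0!}\le O(\varepsilon)+\frac\gamma2.
\]
Fix $\varepsilon=\varepsilon(r,\zeta)$ so that this is at most $\gamma$. Thus, if \eqref{good} fails, then \eqref{small} fails for some $(a,b)\in\mathcal N$. Note that $t_0$ does not depend on $B$.

Set $\bar B=\max\{1,B_1,\ldots,B_{t_0}\}$ and
\[
\lambda=\frac{\varepsilon}{8\Omega^{t_0}},\qquad
L=\frac{5\bar B\sqrt{\log2p}}\lambda,\qquad
\tau=\frac{\lambda^2}{\bar B^2\Omega^2},\qquad
J=\Big\lceil\frac{\bar B^4\Omega^2}{\lambda^4}\Big\rceil.
\]

\emph{Step 3: a matrix that detects $y$.}
Suppose that \eqref{small} fails at $(a,b)$ and that the algorithm draws this pair. We claim that there is a matrix $N$ with $p$ rows such that, with probability at least $(2p)^{-C(r,\zeta,B)}$,
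\begin{equation}\label{N}
|N|\le\bar B,\qquad|N^\top y|\ge4\lambda\Omega,\qquad\|\widehat N-N\|\le\lambda.
\end{equation}

Suppose first that the second condition in \eqref{small} fails for $m$. Then the real or the imaginary part of $\E[\psi A_m^P]$ is a tensor $N$ with $|\ip N{y^{\otimes m}}|>\varepsilon/2$. Regularity and the Cauchy--Schwarz inequality give $|N|\le\bar B$. After reshaping, $|N^\top y|\ge\varepsilon/(2\Omega^{m-1})\ge4\lambda\Omega$. The algorithm draws $\widehat N=N$ with probability at least $1/(3t_0)$.

Suppose instead that the first condition fails for $j$. By \eqref{appell} and regularity,
\begin{equation}\label{flat}
|\kappa_j(u,\cdot)|=\max_{|T|=1}\E[\ip ux\ip T{A^P_{j-1}}]\le\bar B|u|\qquad\text{for all }u\in\R^p.
\end{equation}
Let $E=(y/|y|)^{\otimes(j-2)}$ and $N=\kappa_j(E,\cdot,\cdot)$. Then $|N|\le\bar B$ and $|Ny|\ge\varepsilon/\Omega^{j-1}\ge 4\lambda\Omega$. Write $G=gE+G'$, where $g=\ip GE$ is standard normal and independent of $G'$.

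The matrix slices $N_i$ of $\kappa_j$ satisfy $u^\top(\sum N_i^2)u=|\kappa_j(u,\cdot)|^2$. By Jensen's inequality, (F4) and \eqref{flat},
\[
\E\|\kappa_j(G',\cdot,\cdot)\|\le\E\|\kappa_j(G,\cdot,\cdot)\|\le\bar B\sqrt{2\log2p}.
\]
With probability at least $1/2$, the norm on the left is at most twice this bound. Independently, $g\in[L,L+1]$ with probability at least $(2\pi)^{-1/2}e^{-(L+1)^2/2}\ge(2p)^{-C(r,\zeta,B)}$. On these two events,
\[
\|L^{-1}\kappa_j(G,\cdot,\cdot)-N\|\le\frac{\bar B+2\bar B\sqrt{2\log2p}}L\le\lambda.
\]
The algorithm chooses this $j$ with probability at least $1/(3t_0)$. This proves \eqref{N}.

\emph{Step 4: progress.}
Assume \eqref{N}. By Weyl's inequality, the number of selected vectors is at most the number of singular values of $N$ above $\lambda$, which is at most $\bar B^2/\lambda^2$. Let $\Pi$ be the projection onto their span. Then $\|N^\top(\Id-\Pi)\|\le3\lambda$, so
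\[
\bar B\,|\Pi y|\ge|N^\top\Pi y|\ge4\lambda\Omega-3\lambda\Omega\ge\lambda.
\]
Hence some signed selected vector $u$ has $\ip uy\ge\lambda^2/\bar B^2$. It is drawn with probability at least $\lambda^2/(2\bar B^2)$. In that case
\[
|R-\tau bu^\top|^2=|R|^2-2\tau\ip uy+\tau^2|b|^2\le|R|^2-\frac{\lambda^4}{\bar B^4\Omega^2}.
\]
Initially $|R|=|V|\le1$, so at most $J$ such steps can occur in succession. It follows that, with probability at least $(2p)^{-JC(r,\zeta,B)}$, one of the iterates numbered $0,\ldots,J$ satisfies $|R|\le1$ and \eqref{good}. The independent choice of the number of steps returns the first such iterate with probability $1/(J+1)$. \qed

\subsection{Proof of Proposition \ref{p2}}

We first compare a node with a cluster that it partly contains.

\begin{lem}\label{l2}
Let $I$ be faithful to $\nu$, and let $|S\cap I|\ge2\beta n$. Then $\Sigma\preceq M\Sigma_S$. Moreover, let $m\le t$ and suppose that $\|\mathbf K_l\|\le B_l^2$ for all $l<m$. Then $g=\ip T{A_m^S}$ satisfies $\E_\nu(g-\E_\nu g)^4\le W_m^4$ for every unit tensor $T$. If also $\|\mathbf K_m\|\le B_m^2$, then $|\E_\nu A_m^S|\le e_m$.
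\end{lem}

\begin{proof}
By (F1) and faithfulness, at most $\beta n$ points of $I$ satisfy $|\ip v{x-\mu_S}|\le\beta\sigma(v)/8$. At least $\beta n$ points of $S$ therefore violate this inequality. Hence $v^\top\Sigma_Sv\ge\beta^3\sigma(v)^2/64$, which is the first claim.

Now work in $S$-coordinates, so that $\Sigma\preceq M\Id$, and use induction on $m$. We may take $T$ symmetric. The generating functions satisfy
\[
\frac{e^{\ip zx}}{\E_Se^{\ip zx}}=\frac{e^{\ip zx}}{\E_\nu e^{\ip zx}}\cdot\frac{\E_\nu e^{\ip zx}}{\E_Se^{\ip zx}},
\]
and so
\[
g-\E_\nu g=\sum_{l=1}^m\binom ml\ip T{A^\nu_l\otimes\E_\nu A^S_{m-l}}.
\]
By Lemma \ref{l1} and an affine change of variables, $\ip{T'}{A_l^\nu}$ has $L^4(\nu)$ norm at most $\Gamma_lM^{l/2}|T'|$. By induction, $|\E_\nu A^S_{m-l}|\le e_{m-l}$. The fourth moment bound now follows from \eqref{const}. Finally, if $\|\mathbf K_m\|\le B_m^2$, then
\[
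|\E_\nu g|\le(\E_{S\cap I}g^2)^{1/2}+\{\E_{S\cap I}(g-\E_\nu g)^2\}^{1/2}\le\frac{B_m+W_m}{\sqrt\beta}=e_m.\qedhere
\]
\end{proof}

\emph{Termination.}
The number $s$ in Step 2(b) exists. Otherwise
\[
\sum_{i\in S}(f(x_i)-a)^2\le36\ell^2|S|+\int_{6\ell}^\infty\frac{64n}{\beta s^3}\,ds\le37\ell^2|S|,
\]
whereas $f$ has variance greater than $B_m^2/W_m^2=49\ell^2$ on $S$. A valid $s$ can be found among the values $|f(x_i)-a|$, and at least one point is deleted.

In Step 4, let $X,X'$ be independent copies of $\ip ux$ under $P_S$, and let $\theta=\mathbb P(|X-a|>1/2)$. Regularity gives $\E X^4\le1+B_2^2$, so $\E(X-X')^4\le4B_2^2$. Therefore
\[
2=\E(X-X')^2\le1+(2\theta\cdot4B_2^2)^{1/2},
\]
and $\theta\ge1/(8B_2^2)$. The second deletion in Step 4 thus removes at least $\beta n/(4B_2^2)$ points. So does every other deletion at a node with two children. Each path has at most $4B_2^2/\beta$ such nodes and at most $n+1$ nodes in all. This proves the bounds on the running time and on $|\mathcal S|$. It also shows that Step 3 is executed at most $C(\beta)$ times.

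\emph{Proof of (a).}
Call a deletion \emph{safe} if at most a fraction $\beta$ of the deleted points belong to $I$. After any sequence of safe deletions, $|I\setminus S|\le\beta n$ and $|S\cap I|\ge3\beta n$. By Lemma \ref{l2}, such a node is not discarded. It suffices to show that such a node, if it is not output, has a child obtained by a safe deletion.

In Step 2, put $\bar f=\E_\nu f$. By Lemma \ref{l2} and faithfulness, for every $s>0$ at most $2n/s^4$ points of $I$ have $|f-\bar f|\ge s$. For $s=\ell$, this is at most $\beta^2n$.

In case (a), one of the two deleted sets lies in $\{|f-\bar f|\ge\ell\}$. It has at least $\beta n$ points, so its deletion is safe.

In case (b), more than $\beta n$ points of $S$ have $|f-\bar f|<\ell$. Hence $a-\ell<\bar f<b+\ell$, and $|\bar f-a|\le3\ell\le s/2$. Every deleted point has $|f-\bar f|\ge s/2$. At most $32n/s^4$ of them lie in $I$, so the deletion is safe.

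In Step 4, deleting the slab is safe unless it contains more than $\beta^2n/2$ points of $I$. Suppose that it does, and let $\sigma=\sigma(u)$. By (F1) and faithfulness, $\beta^2/2<16h/\sigma+\beta^2/4$. Thus
\[
\sigma<64h/\beta^2\le\beta/(12B_2).
\]
By Chebyshev's inequality, some point of $I$ in the slab has $|\ip u{x-\mu}|\le2\sigma/\beta$. Hence $|\ip u\mu-a|\le4h+2\sigma/\beta\le1/4$. The number of points of $I$ with $|\ip ux-a|>1/2$ is then at most $32n\sigma^2\le\beta^2n/(4B_2^2)$. The second deletion is therefore safe.

\emph{Proof of (b).}
We first show that, with the stated probability,
\begin{equation}\label{spread}
\text{no $S\in\mathcal S$ has $\beta n$ or more points in a slab of half-width $h$ in $S$-coordinates.}
\end{equation}
Suppose that a node reaching Step 3 has such a slab $\{|\ip vx-a|\le h\}$. Let $\theta=\beta n/|S|\ge\beta$. Apply Proposition \ref{p1} with $V=v^\top$ and $\varphi(y,y')=h[2-|y+y'-a|/h]_0^1$. Except with probability $e^{-n}$, some run returns $U$ with
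\[
\mathbb P(|Ux+R\xi-a|\le2h)\ge\theta-\beta/4\ge3\theta/4.
\]
Conditioning on $x$ bounds the left side by $2h/|R|$. Hence $|R|\le8h/(3\beta)\le1/2$ and $|U|\ge1/2$. Conditioning on $\xi$ instead gives a slab normal to $U$, of half-width at most $4h$, with $P_S$-mass at least $3\theta/4$. Step 3 finds a slab, and $S$ is not output. A union bound gives \eqref{spread}.

Now let $S\in\mathcal S$ and $|S\cap I|\ge2\beta n$. For a unit vector $v$, \eqref{spread} shows that at least $\beta n$ points of $I$ have $|\ip v{x-\mu}|>h$. Faithfulness gives $\beta nh^2\le2n\sigma(v)^2$, which is the first bound. Lemma \ref{l2} with $m=1,2$ gives $|\mu|\le e_1$ and $|\Sigma+\mu\mu^\top-\Id|\le e_2$. \qed

\subsection{Proof of Theorem \ref{t1}}

The running time follows from Proposition \ref{p2} and $K\le1/w$. By (F1), $q(s)\ge1-2s$, so the hypothesis forces $\Delta\ge1/(4c)$. Taking $c$ small thus makes $\Delta$ larger than any required absolute constant. Also, $n$ exceeds any required function of $w$.

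Let $I_k=\{i:Y_i=k\}$ and $v_{jk}=(\Sigma_j+\Sigma_k)^{-1}(\mu_j-\mu_k)$. Call $i\in I_k$ \emph{exceptional} if $|\ip{v_{jk}}{x_i-\mu_k}|\ge\Delta_{jk}^2/4$ for some $j\neq k$. Since $\sigma_k(v_{jk})\le\Delta_{jk}$, this has probability at most $Kq(\Delta/4)$. By Lemma \ref{l3} below, Hoeffding's inequality and the Vapnik--Chervonenkis inequality, the following hold with probability at least $1-n^{-1/2}/2$.
\begin{itemize}
\item Each $I_k$ is faithful to $\nu_k$, and $|I_k|\ge wn/2=4\beta n$.
\item At most $\{Kq(\Delta/4)+n^{-1/3}\}n$ points are exceptional.
\item Empirical and true probabilities differ by at most $\delta_n=n^{-2/5}$ on all events determined by the label and by at most $2K^2$ halfspaces.
\end{itemize}
We also assume the conclusions of Proposition \ref{p2} and the success of the $K$ searches in Step 1 below. These fail with probability at most $C(w)e^{-n}$.

\emph{Step 1: the list contains each cluster, approximately.}
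Fix $k$. Take $S\in\mathcal S$ with $|I_k\setminus S|\le\beta n$, and use $S$-coordinates. Proposition \ref{p2}(b) gives $\Sigma_k\succeq h_0^2\Id$, where $h_0^2=\beta h^2/2$. Put $\omega=h_0/\sqrt K$.

For $j\ne k$, let $v_j$ be the positive multiple of $v_{jk}$ of length $K^{-1/2}$, and let $V$ have rows $v_j^\top$. Then $|V|\le1$ and $\ip{v_j}{\mu_j-\mu_k}\ge\Delta\sigma_k(v_j)\ge8\omega$. Define the $1$-Lipschitz function
\[
\rho(y)=\max_{j\ne k}\{y_j-\ip{v_j}{\mu_j+\mu_k}/2\}.
\]
A non-exceptional point has $\rho(Vx_i)\le-2\omega$ if $i\in I_k$, and $\rho(Vx_i)\ge2\omega$ otherwise. Let $\theta$ be the fraction of exceptional points in $S$, so that $\theta\le\{Kq(\Delta/4)+n^{-1/3}\}/\beta$.

Except with probability $e^{-n}$, some output $U$ satisfies the conclusion of Proposition \ref{p1} for this $V$. Put
\[
\phi=\Big[\frac{\omega-\rho}{2\omega}\Big]_0^1,\qquad\chi=\Big[2-\frac{|\rho|}\omega\Big]_0^1,\qquad\bar\phi(y)=\E\phi(y+R\xi).
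\]
At non-exceptional points, $\phi(Vx_i)$ is the indicator of $i\in I_k$, and $\chi(Vx_i)=0$. The gradient of $\xi\mapsto\phi(y+R\xi)$ has norm at most $1/(2\omega)$, and it vanishes where $|\rho|>\omega$. The Gaussian Poincar\'e inequality, followed by \eqref{good}, gives
\[
a_0:=\E\{\phi(Ux+R\xi)-\bar\phi(Ux)\}^2\le\frac{\E\chi(Ux+R\xi)}{4\omega^2}\le\frac{\theta+\zeta/\omega}{4\omega^2}.
\]
The function $\{\phi(y+y')-\bar\phi(y)\}^2$ is $(2/\omega)$-Lipschitz. Using \eqref{good} again,
\[
\E\{\phi(Vx)-\phi(Ux+R\xi)\}^2=\E\{\phi(Vx)-\bar\phi(Ux)\}^2+a_0\le2a_0+2\zeta/\omega.
\]
Fix a value of $\xi$ for which the average over $x\sim P_S$ obeys this bound. Let
\[
Z=\{i\in S:\rho(Ux_i+R\xi)\le0\}.
\]
This is one of the sets formed in Algorithm \ref{a3}. Each non-exceptional point of $Z\triangle(S\cap I_k)$ contributes a square of at least $1/4$. Therefore
\[
\frac{|Z\triangle(S\cap I_k)|}{|S|}\le\theta':=\frac{3\theta}{\omega^2}+\frac{10\zeta}{\omega^3}.
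\]
The numbers $K,B_2,e_1,1/h_0$ and $1/\omega$ are bounded by absolute powers of $1/w$ that do not depend on $C$ or $C_2$. We can thus choose $C$ and $C_2$ so that
\begin{equation}\label{theta}
\theta'\le\beta,\qquad 8(1+B_2^2+e_1^4)\,\theta'\le\beta^2h_0^4.
\end{equation}

\emph{Step 2: the moments of $Z$.}
By \eqref{theta}, $|Z\cap I_k|\ge|I_k|/2$ and $|Z|\le2|I_k|$. For a unit vector $v$, we have $\E_S\ip v{x-\mu_k}^4\le8(1+B_2^2+e_1^4)$. The Cauchy--Schwarz inequality and \eqref{theta} give
\[
\sum_{i\in Z\setminus I_k}\ip v{x_i-\mu_k}^2\le\beta nh_0^2\le|I_k|\sigma_k(v)^2.
\]
Together with faithfulness, this yields $\E_Z\ip v{x-\mu_k}^2\le6\sigma_k(v)^2$. On the other hand, by (F1) and faithfulness, at most $|I_k|/4$ points of $I_k$ satisfy $|\ip v{x-\mu_Z}|\le\sigma_k(v)/32$. At least $|Z|/8$ points of $Z$ therefore violate this inequality. We conclude that
\begin{equation}\label{moments}
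2^{-13}\Sigma_k\preceq\Sigma_Z\preceq6\Sigma_k,\qquad|\Sigma_k^{-1/2}(\mu_Z-\mu_k)|\le3.
\end{equation}

\emph{Step 3: one tuple covers almost everything.}
Take the tuple formed by these $K$ sets. By \eqref{moments}, $\widehat\Delta_{jk}\ge(\Delta-6)/\sqrt6$ and $\sigma_k(\widehat v_{jk})\le91\widehat\Delta_{jk}$. If $x\notin\mathcal C_k$, then for some $j$
\[
\frac{|\ip{\widehat v_{jk}}{x-\mu_k}|}{\sigma_k(\widehat v_{jk})}\ge\frac{\widehat\Delta_{jk}}{364}-3\ge c\Delta,
\]
provided that $c$ is small. Hence $\nu_k(\mathcal C_k)\ge1-Kq(c\Delta)$, and this tuple is admissible in Step 4 of Algorithm \ref{a3}. The tuple actually chosen therefore leaves uncovered a set of true probability
\[
u\le Kq(c\Delta)+2\delta_n<w^2/8.
\]

\emph{Step 4: the chosen cells are the clusters.}
Now let $\mathcal C_1,\ldots,\mathcal C_K$ be the chosen cells. Let $u_l$ be the $\nu_l$-mass of the uncovered set. Then $\sum_l\pi_lu_l=u$ and $u_l<1/(8K)$.

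By construction, $3\mathcal C_k$ is disjoint from $\mathcal C_j$ for every $j\ne k$. So $3\mathcal C_k\setminus\mathcal C_k$ is uncovered, and (F3) gives
\[
\nu_l(\mathcal C_k)\{1-\nu_l(\mathcal C_k)\}\le\nu_l(3\mathcal C_k\setminus\mathcal C_k)\le u_l.
\]
Each $\nu_l(\mathcal C_k)$ is thus at most $2u_l$ or at least $1-2u_l$. These masses sum over $k$ to $1-u_l>2Ku_l$. Hence there is an index $k(l)$ with $\nu_l(\mathcal C_{k(l)})\ge1-2u_l$, and
\[
\mathbb P(x\notin\mathcal C_{k(Y)})\le2u.
\]
A cell outside the range of $l\mapsto k(l)$ would have empirical mass at most $2u+\delta_n<w/2$, which is excluded. So this map is a permutation. Both misclustering rates are at most $2u+\delta_n\le2Kq(c\Delta)+n^{-1/3}$. The last statement of the theorem follows from $q(s)\le e^{1-s}$ and $K\le1/w$. \qed

\subsection{Proof of Theorem \ref{t2}}

Run Algorithm \ref{a2} with $\beta=\epsilon w^2/10$. Choose $S_1,\ldots,S_K\in\mathcal S$ with the largest union, and label each point by the first set that contains it.

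Let $I_k$ consist of the unreplaced points with label $k$. With the required probability, each original cluster has at least $0.9wn$ points and satisfies Lemma \ref{l3}, and Proposition \ref{p2} applies. Then $|I_k|\ge0.8wn$, and $I_k$ is faithful to $\nu_k$. By Proposition \ref{p2}(a), the chosen sets leave at most $(\eta+K\beta)n\le0.2wn$ points uncovered.

Say that $S$ \emph{represents} $k$ if $|S\cap I_k|\ge2\beta n$. If one $S\in\mathcal S$ represented two clusters, Proposition \ref{p2}(b) would bound their discrepancy $D$ by an absolute power of $1/\beta$. This contradicts the hypothesis when $C$ is large. If some cluster were represented by no chosen set, at least $(0.8w-2K\beta)n\ge0.6wn$ points would be uncovered, which is impossible. Representation is therefore a bijection between the chosen sets and the clusters.

A mislabeled point was replaced, or is uncovered, or lies in a chosen set that does not represent its cluster. There are at most $(2\eta+K\beta+2K^2\beta)n\le(2\eta+\epsilon)n$ such points. \qed

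\subsection{Proof of Theorem \ref{t3}}

Run Algorithm \ref{a2} with $\beta=\alpha^2/16$. While some $S\in\mathcal S$ contains at least $\alpha n/4$ points not yet covered, choose it and output $(\mu_S,\Sigma_S)$. At most $4/\alpha$ sets are chosen.

By Lemma \ref{l3}, the i.i.d.\ sample $I$ is faithful. The set given by Proposition \ref{p2}(a) misses at most $\alpha n/4$ points of $I$, and at termination it has fewer than $\alpha n/4$ uncovered points. The chosen sets thus cover at least $\alpha n/2$ points of $I$. One of them contains at least $\alpha^2n/8=2\beta n$ of these points. Proposition \ref{p2}(b) and the affine invariance of $D$ complete the proof. \qed

\subsection{Technical lemmas and their proofs}\label{stech}

\begin{lem}\label{l3}
Consider $n'\ge(2p)^{C(\beta,t)}$ independent observations from a log-concave law $\nu$. With probability at least $1-(n')^{-3/4}$, every subset containing at least three quarters of them is faithful to $\nu$.
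\end{lem}

\begin{proof}
Take an orthonormal basis in $L^2(\nu)$ of the polynomials of degree at most $2t$. It has at most $(2p)^{2t}$ elements. By (F2), its empirical Gram matrix $\widehat G$ satisfies $\E|\widehat G-\Id|^2\le C(t)(2p)^{4t}/n'$. By Markov's inequality, $\widehat G\preceq\frac32\Id$ except with probability $(n')^{-3/4}/2$. Slabs have Vapnik--Chervonenkis dimension $O(p)$. So, with the same failure probability, their empirical masses exceed their true masses by at most $\beta^2/8$. Passing to the subset multiplies averages of non-negative functions by at most $4/3$.
\end{proof}

It remains to prove Lemma \ref{l1}. The ideas in the rest of this supplement come from recent work on the thin-shell and Kannan--Lov\'asz--Simonovits problems. Lemma \ref{l4} and its proof are due to \citet{Letwin}, building on \citet{CK}. The induction in Section \ref{sl1} adapts a cumulant argument of \citet{BKL}. These three preprints are cited from memory. We give full proofs from earlier published results, so that nothing here depends on them.

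\begin{lem}\label{l4}
If $X$ is isotropic and log-concave and $Q$ is symmetric, then $\var(X^\top QX)\le8|Q|^2$.
\end{lem}

\begin{proof}
The claim is preserved under convergence of moments. We may therefore convolve with a small Gaussian, restrict to a large ball and standardize. So assume that $X$ has density $e^{-\rho}$ on a bounded open convex set, where $\rho$ is convex with bounded derivatives of all orders. Assume also that $Q$ is invertible.

By the moment measure theorem and the Hessian bound of \citet{Klartag}, there is a smooth convex function $\psi$ on $\R^p$ with the following properties. The function $e^{-\psi}$ is a probability density. The map $\nabla\psi$ is a diffeomorphism onto the above convex set, and it pushes $e^{-\psi}$ forward to the law of $X$. The Hessian $H=\nabla^2\psi$ is positive definite and bounded.

Take expectations under $e^{-\psi}$, with $X=\nabla\psi$. Integration by parts gives
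\begin{equation}\label{stein}
\E[Xg(X)]=\E[H\nabla g(X)]\qquad\text{for smooth }g.
\end{equation}
In particular, $\E H=\Id$. Let $F=(Q^2)^{1/2}$. We first prove that
\begin{equation}\label{FH}
\E\,\tr(FHFH)\le2|F|^2.
\end{equation}

Write $H^{ab}$ for the entries of $H^{-1}$, use subscripts for derivatives, and sum over repeated indices. Derivatives of $\rho$ are evaluated at $\nabla\psi$. Let $\mathcal Lg=H^{ab}g_{ab}-\rho_ag_a$. Differentiating $\log\det H=\rho(\nabla\psi)-\psi$ once shows that $\mathcal Lg=e^{\psi}\mathrm{div}(e^{-\psi}H^{-1}\nabla g)$. Differentiating twice gives
\[
\mathcal LH=\Theta-H+H(\nabla^2\rho)H,\qquad\Theta_{ij}=H^{ac}H^{bd}\psi_{abi}\psi_{cdj}.
\]
Put $s=\frac12\tr(FHFH)$ and $d=H^{ab}\tr(F\,\partial_aH\,F\,\partial_bH)\ge0$. Since $\rho$ is convex,
\[
\mathcal Ls\ge\tr(FHF\Theta)-2s+d.
\]
At a given point, let $\Psi$ be the symmetric tensor obtained by applying $H^{-1/2}$ to each index of $\nabla^3\psi$. Use an orthonormal basis in which $H^{1/2}FH^{1/2}$ is diagonal, with entries $f_i$. Then
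\[
\tr(FHF\Theta)=\sum_{i,j,k}f_i^2\Psi_{ijk}^2\ge\sum_{i,j,k}f_if_j\Psi_{ijk}^2=d.
\]
Hence $\mathcal Ls\ge2d-2s$.

To integrate this inequality, let $\chi_k=\chi(\psi/k)$, where $\chi$ is smooth and non-increasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Each $\chi_k$ has compact support. The function $\mathcal L\psi=p-\ip{\nabla\rho}{\nabla\psi}$ is bounded, and
\[
\E[\ip{H^{-1}\nabla\psi}{\nabla\psi}\mathbf 1\{\psi<2k\}]=\E[(2k-\psi)_+\mathcal L\psi]=O(k).
\]
The chain rule now gives $\E|\mathcal L\chi_k|=O(1/k)$. Since $s$ is bounded, $\E[\chi_k\mathcal Ls]=\E[s\mathcal L\chi_k]\to0$. Fatou's lemma yields $\E d\le\E s$.

Apply the Brascamp--Lieb inequality $\var(g)\le\E\ip{H^{-1}\nabla g}{\nabla g}$ to each entry of $F^{1/2}HF^{1/2}$ and sum. This gives $2\E s-|F|^2\le\E d\le\E s$, which is \eqref{FH}.

Finally, we use the following inequality of \citet{BaK}. If $X'$ is log-concave and $g$ is a polynomial with $\E\nabla g(X')=0$, then
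\[
\var\,g(X')\le\sum_i\sup\big\{(\E[\partial_ig(X')\varphi(X')])^2:\ \varphi\text{ smooth and compactly supported},\ \E|\nabla\varphi(X')|^2\le1\big\}.
\]
Take $X'=F^{1/2}X$ and $g(z)=z^\top Oz$, where $O=F^{-1/2}QF^{-1/2}$ is symmetric and orthogonal. By \eqref{stein},
\[
\E[\nabla g(X')\varphi(X')]=2\E[OF^{1/2}HF^{1/2}\nabla\varphi(X')].
\]
The Cauchy--Schwarz inequality and \eqref{FH} give $\var(X^\top QX)\le4\E\,\tr(FHFH)\le8|Q|^2$.
\end{proof}

\subsection{Proof of Lemma \ref{l1}}\label{sl1}

By (F2), it suffices to bound the $L^2$ norm. By truncation, we may assume compact support. Let $\nu$ be a compactly supported log-concave law with covariance $\Sigma$, and let $f$ be bounded on its support. Let $F(z)$ and $\mu(z)$ be the means of $f$ and $x$ under the law proportional to $e^{\ip zx}\nu(dx)$. Put
\[
T_l=\nabla^lF(0)=\E_\nu[fA_l^\nu],\qquad N_l=\ip{T_l}{(\Sigma^{-1})^{\otimes l}T_l}.
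\]
The numbers $N_l$ are affine invariant. By duality, it suffices to prove that
\begin{equation}\label{claim}
N_l\le C(l)\,\E_\nu f^2\qquad\text{for all such $\nu$ and $f$.}
\end{equation}
For $l=1$, this is Bessel's inequality. For $l=2$, it follows from Lemma \ref{l4}. By \eqref{appell}, the case of linear $f$ in \eqref{claim} gives
\begin{equation}\label{cum}
|\kappa_{l+1}(u,\cdot)|^2\le C(l)|u|^2\qquad\text{when $\nu$ is isotropic.}
\end{equation}

Assume \eqref{claim} for all $l\le m$, where $m\ge2$. Run the stochastic localization process of \citet{Eldan},
\[
d\nu_s(x)=\ip{x-\mu_s}{\Sigma_s^{-1/2}db_s}\,\nu_s(x),\qquad\nu_0=\nu.
\]
Here $b_s$ is a standard Brownian motion, and $\mu_s,\Sigma_s$ are the mean and covariance of $\nu_s$. The process exists for all $s\ge0$. Each $\nu_s$ equals $\nu$ times a Gaussian factor and is therefore log-concave, and $\E_{\nu_s}f^2$ is a martingale. Define all the above quantities for $\nu_s$.

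By affine invariance, we may compute drifts at a given time in coordinates where $\nu_s$ is isotropic. It\^o's formula for a quotient gives
\[
dF(z)=\ip{\nabla F(z)}{db}-\ip{\nabla F(z)}{\mu(z)-\mu(0)}\,ds.
\]
Differentiating $l$ times at $z=0$ yields
\[
dT_l=\sum_iT_{l+1}(\mathbf e_i,\cdot)\,db_i-D_l\,ds,
\]
where $(\mathbf e_i)$ is the standard basis. The tensor $D_l$ is a sum of $2^l-1$ terms. Each is a contraction of $\kappa_{j+1}$ with $T_{l-j+1}$ along one index, for some $1\le j\le l$. For $j\le m$, \eqref{cum} bounds the norm of such a term by $C(m)|T_{l-j+1}|$.

For $l\le m+1$, the only other term is $\kappa_{m+2}(T_1,\cdot)$, which occurs when $l=m+1$. We handle it by running the argument twice. The first time, $f$ is affine, and this term equals $T_{m+1}$. The conclusion then supplies \eqref{cum} for $l=m+1$. The second time, $f$ is arbitrary, and the term has norm at most $C(m)|T_1|$. In both cases,
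\[
|D_l|^2\le C(m)(N_1+\cdots+N_l),\qquad l\le m+1.
\]

Next, $d\Sigma=\sum_iH_i\,db_i-\Id\,ds$, where $H_i=\kappa_3(\mathbf e_i,\cdot,\cdot)$. By \eqref{cum}, $\sum_iH_i^2\preceq C\Id$. Let $H_i^{(a)}$ denote $H_i$ acting on the $a$-th index of a tensor of order $l$, and put $\mathbf H_i=\sum_aH_i^{(a)}$. By It\^o's formula, $(\Sigma^{-1})^{\otimes l}$ has martingale part $-\sum_i\mathbf H_i\,db_i$ and drift
\[
l\,\Id+\frac12\sum_i\Big\{\mathbf H_i^2+\sum_a(H_i^{(a)})^2\Big\}\succeq0.
\]
Moreover, $\sum_i|\mathbf H_iT_l|^2\le Cl^2N_l$. For $l\le m+1$, the drift of $N_l$ is therefore at least
\[
N_{l+1}-2\sum_i\ip{T_{l+1}(\mathbf e_i,\cdot)}{\mathbf H_iT_l}-2\ip{T_l}{D_l}\ \ge\ \frac12N_{l+1}-C_*(N_1+\cdots+N_l),
\]
where $C_*$ depends only on $m$.

Let $\Phi=N_{m+1}+2(C_*+1)N_m$. By the last inequality and the induction hypothesis, the drift of $\Phi$ is at least $\Phi-C^*\E_{\nu_s}f^2$, for some $C^*$ depending only on $m$. Put $\Xi_s=\Phi_s-C^*\E_{\nu_s}f^2$. Then $e^{-s}\Xi_s$ is a local submartingale.

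The moments of isotropic log-concave laws are uniformly bounded in a fixed dimension. So $|\Xi_s|$ is bounded by a constant depending only on $p$, $m$ and $\sup|f|$. Hence $\Xi_0\le e^{-s}\E\Xi_s$, and the right side tends to $0$ as $s\to\infty$. It follows that $N_{m+1}\le C^*\E_\nu f^2$, which completes the induction. \qed

\end{document}
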